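\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\one}{\mathbf{1}}
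\newcommand{\Map}{\mathsf{Map}}
\newcommand{\SN}{\mathsf{SN}}
\newcommand{\vect}{\mathsf{vect}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}

\title[Stable cohomology of conformal blocks]{Stable cohomology of conformal blocks of modular fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
A modular fusion category, such as the one attached to a strongly rational vertex operator algebra, gives rise to a local system of conformal blocks on the moduli space of curves of genus $g$. When the framing anomaly vanishes, we compute its cohomology in a range of degrees growing linearly with $g$: it is the cohomology of the moduli space tensored with the space of flat sections. If the category is pseudo-unitary, the flat sections in large genus have a basis indexed by Lagrangian algebras. Hence every modular invariant partition function of large genus is a unique linear combination of those of Fuchs--Runkel--Schweigert, with no gluing condition imposed. As consequences, the quantum representations of every modular fusion category are cohomologically rigid in large genus, and those of a pseudo-unitary one are irreducible in large genus precisely when it has only one indecomposable module category.
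\end{abstract}

\maketitle

\section{Introduction}

Roughly speaking, a modular functor attaches to every surface a representation of its mapping class group, compatibly with cutting. Damiolini and Woike \cite{DW} proved that the conformal blocks of a strongly rational vertex operator algebra form a modular functor, namely the Reshetikhin--Turaev modular functor of a modular fusion category. Their main application is the existence of flat sections in every genus, provided by the correlators of Fuchs--Runkel--Schweigert (FRS). This leaves open the basic questions about the individual local systems. What are \emph{all} their flat sections? Are they irreducible? Can they be deformed? These questions concern cohomology in degrees $0$ and $1$. In this paper we compute the cohomology in any given degree once the genus is large.

Let $\Cc$ be a modular fusion category, $\VV_g$ the space that it assigns to a closed surface of genus $g$, and $\Map_g$ the mapping class group. If $\Cc$ is \emph{anomaly-free}, meaning that its two Gauss sums agree, then $\Map_g$ acts linearly on $\VV_g$. For arbitrary $\Cc$ this applies to $\Cc\boxtimes\overline{\Cc}$, whose representation is $\End(\VV_g)$.

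\begin{customthm}{\ref{thm:main}}
Let $\Cc$ be an anomaly-free modular fusion category. There is an integer $N$, depending only on $\Cc$, such that the product map
\[
(\VV_g^*)^{\Map_g}\otimes H^k(\Map_g;\CC)\longrightarrow H^k(\Map_g;\VV_g^*)
\]
is an isomorphism whenever $g\ge N(k+1)$. The dimension of $(\VV_g^*)^{\Map_g}$ is constant for $g\ge N$.
\end{customthm}

In this range $H^*(\Map_g;\CC)$ is the polynomial ring on the $\kappa$-classes, by the theorems of Harer \cite{Har85} and Madsen--Weiss \cite{MW}. Theorem~\ref{thm:main} thus extends Mumford's conjecture to coefficients in conformal blocks.

The closest earlier results in higher degree concern representations with finite image. If $\Cc$ is the Drinfeld center of $\vect_G$ for a finite group $G$, then $\VV_g$ is the permutation representation on $G$-bundles. Its invariants in large genus were found by Livingston \cite{Liv} and Dunfield--Thurston \cite{DT}. Putman proved homological stability for surfaces with $G$-bundles \cite{Put1} and computed the stable cohomology of moduli spaces with level structure \cite{Put2}. Most quantum representations have infinite image, and their dimensions grow exponentially, so they are also outside the scope of the stability theorems for polynomial coefficient systems.

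We describe two groups of consequences before turning to the proof.

\subsection{The classification of modular invariants}
A Lagrangian algebra $L$ in $\Cc$ has a partition function $z_{L,g}\in(\VV_g^*)^{\Map_g}$ in every genus. In genus one there are, in general, many other invariants, and different algebras can have the same partition function. Both phenomena disappear in large genus. We call $\Cc$ \emph{pseudo-unitary} if its simple objects have positive dimension.

\begin{customthm}{\ref{thm:lagrangian}}
Let $\Cc$ be anomaly-free and pseudo-unitary. For $g\ge N$, the partition functions $z_{L,g}$, where $L$ runs over the isomorphism classes of Lagrangian algebras in $\Cc$, form a basis of $(\VV_g^*)^{\Map_g}$.
\end{customthm}

The FRS Theorem \cite{FRS,FFRS} concerns systems of correlators, on all surfaces at once, that are compatible with gluing. Theorem~\ref{thm:lagrangian} gives a converse that needs only invariance in a single large genus. For pointed categories, statements of this kind belong to the invariant theory of self-dual codes \cite{NRS}. The general statement has been an expectation in the physics literature on ensemble holography, see \cite{DS,Bar}.

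\subsection{Irreducibility and rigidity}
Applying the two theorems to $\Cc\boxtimes\overline{\Cc}$ removes the condition on the anomaly.

\begin{customthm}{\ref{thm:rigid}}
Let $\Cc$ be any modular fusion category and let $g$ be sufficiently large. Then $H^1(\Map_g;\End\VV_g)=0$. If $\Cc$ is pseudo-unitary, the dimension of the commutant of $\Map_g$ in $\End\VV_g$ is the number of indecomposable semisimple module categories over $\Cc$.
\end{customthm}

Rigidity was proved by Godfard for the $SU(2)$ and $SO(3)$ representations at prime levels, with explicit bounds on the genus \cite{God1,God2}. Irreducibility for $SU(2)$ at special levels is due to Roberts \cite{Rob} and Korinman \cite{Kor}. Andersen--Fjelstad \cite{AF} and Romaidis--Runkel \cite{RR} showed that additional module categories force reducibility. Theorem~\ref{thm:rigid} says that for pseudo-unitary categories in large genus this is the only source of reducibility.

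\subsection{On the proof of Theorem~\ref{thm:main}}
The coinvariants of surfaces with one boundary circle form a graded commutative algebra $A$ in the ind-completion of $\Cc$, with a distinguished element $u$ given by the solid torus. The proof has three steps.

First, we show that $\bar A=A/(u-1)$ is a separable algebra of finite length. Two diffeomorphisms of a handlebody imply that a handle acts on $\bar A$-modules as a central idempotent. Finiteness comes from a polynomial identity, obtained by comparing $n!$ braids with an exponentially growing morphism space. We borrow this comparison from Etingof--Penneys \cite{EP}.

Second, we deduce homological stability by the method of Ellenberg--Venkatesh--Westerland \cite{EVW}.

Third, we compute the stable homology one simple factor of $\bar A$ at a time. Localizing at components in this way follows the strategy of Landesman--Levy for Hurwitz spaces \cite{LL}, but the computation is different. Each factor yields a string-net model together with a symmetric subcategory $\Ec$. We resolve the nets that leave $\Ec$ by a complex of arcs. We then attach handles in a way that induces zero on the first page of the resulting spectral sequence. Doing so $k+1$ times kills every unwanted class of degree $k$.

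\subsection{Further directions}
Our proof gives no explicit value for $N$. It also uses semisimplicity throughout. We return to both points in Section~\ref{sec:questions}.

\subsection{Plan of the paper}
Section~\ref{sec:background} recalls the results that we use. Section~\ref{sec:algebra} carries out the first two steps above. Theorem~\ref{thm:main} is stated and proved in Section~\ref{sec:stable}. Its consequences are derived in Section~\ref{sec:final}.

\section{Modular fusion categories and associated conformal blocks}\label{sec:background}

We work over $\CC$. The dimension and twist of an object $X$ are denoted $d_X$ and $\theta_X$, and $\Irr$ stands for a set of representatives of the simple objects. Until Section~\ref{sec:rigid}, $\Cc$ is a modular fusion category whose Gauss sums $p_\pm=\sum_{X\in\Irr\Cc}\theta_X^{\pm1}d_X^2$ are equal. Then $p_+^2=\dim\Cc$, and the Reshetikhin--Turaev theory built with this square root has no anomaly.

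\subsection{Mapping class group representations}\label{sec:reps}
Let $\Sigma_g$ be the oriented surface of genus $g$ with one boundary circle, and let $\Gamma_g$ be its mapping class group. Mapping classes always fix the boundary pointwise. We write $\natural$ for boundary connected sum. Put $\LL=\bigoplus_{X\in\Irr\Cc}X\otimes X^*$. As a coend, it receives a map $\iota_X\colon X\otimes X^*\to\LL$ for every object $X$. We set $u=\iota_\one\colon\one\to\LL$.

Let $D_g$ be a disk with $g$ holes in a row and a \emph{base} interval at the bottom of its outer circle. We identify $\Sigma_g$ with the boundary of the handlebody $D_g\times[0,1]$, with the thickened base removed. A \emph{cut system} consists of $g$ disjoint arcs joining the holes to the outer circle, away from the base. In the standard one the arcs go straight up. A ribbon diagram in $D_g$ that ends on the base with label $W$ gives, by cutting along the standard system, a morphism $W\to\LL^{\otimes g}$. The space $\Hom(W,\LL^{\otimes g})$ is the one assigned to $\Sigma_g$ with boundary label $W$, so $\Gamma_g$ acts on the object $\LL^{\otimes g}$. We use the following standard properties \cite{Tur,BK,Lyu}.
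\begin{enumerate}[label=(M\arabic*)]
\item The actions are compatible with the maps $\Gamma_g\times\Gamma_h\to\Gamma_{g+h}$ given by $\natural$.
\item Diffeomorphisms of the handlebody that fix the base act by moving diagrams. In particular, the braidings of adjacent factors of $\LL^{\otimes g}$, its twist, and the automorphism $\bigoplus_X\theta_X\otimes\id$ of $\LL$ are given by mapping classes.
\item There is an element of $\Gamma_1$ sending $u$ to $p_+^{-1}\sum_{X\in\Irr\Cc}d_X\,\iota_X\circ\mathrm{coev}_X$.
\end{enumerate}
The action on $\VV_g=\Hom(\one,\LL^{\otimes g})$ factors through $\Map_g$.

\subsection{Commutative algebras}\label{sec:algebras}
We need the following theorem of Coulembier--Stroi\'nski--Tubbenhauer. They state it for exact algebras, which in a fusion category are the separable ones \cite[Proposition~2.7]{DMNO}.

\begin{theorem}[\cite{CST}]\label{thm:CST}
For an algebra in a fusion category, the following are equivalent: it has no nonzero nilpotent ideal; it is a finite product of simple algebras; it is separable.
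\end{theorem}

Let $Q$ be a commutative algebra with trivial twist in the ind-completion of $\Cc$. The free modules $F(X)=Q\otimes X$, for $X\in\Cc$, form a pivotal monoidal category, and $F$ is a pivotal functor. One of the two crossings makes $F(X)$ central: a strand labeled by $F(X)$ can be moved across any module map.

Let $B\in\Cc$ be a simple commutative algebra with trivial twist. Then $B$ is separable, $\Hom(\one,B)=\CC$, and $\dim B\ne0$. By \cite{KO} and \cite[Corollary~3.30]{DMNO}, the category $\Bc=\Cc_B$ of $B$-modules is spherical fusion, with $d_M=\dim_\Cc M/\dim B$. The local modules form a modular fusion category $\Dc$ of dimension $\dim\Cc/(\dim B)^2$. There is a ribbon equivalence
\begin{equation}\label{eq:center}
Z(\Bc)\simeq\Cc\boxtimes\overline{\Dc},
\end{equation}
under which the forgetful functor sends $X\boxtimes Y$ to $F(X)\otimes Y$. The algebra $B$ is called \emph{Lagrangian} if $(\dim B)^2=\dim\Cc$.

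\subsection{String-nets}\label{sec:nets}
Let $\Bc$ be a spherical fusion category. For a compact oriented surface $P$, the space $\SN(P)$ is spanned by $\Bc$-labeled graphs in the interior of $P$, modulo the relations that hold in disks. We write $\SN(P;M_1,\dots,M_r)$ when strands with these labels end at fixed points of $\partial P$. Nets can be glued along boundary intervals. If $P|a$ is obtained by cutting $P$ along a proper arc $a$, gluing is an isomorphism
\begin{equation}\label{eq:cut}
\bigoplus_{M\in\Irr\Bc}\SN(P|a;M,M^*)\cong\SN(P),
\end{equation}
also in the presence of further boundary labels.

The center $Z(\Bc)$ is anomaly-free. Let $\LL_Z$ be its coend and $U\colon Z(\Bc)\to\Bc$ the forgetful functor. String-nets realize the modular functor of $Z(\Bc)$ \cite{Kir,Bart,MSWY}. In particular, there are $\Gamma_g$-equivariant isomorphisms
\begin{equation}\label{eq:SNRT}
\Hom_\Bc(M,U\LL_Z^{\otimes g})\cong\SN(\Sigma_g;M),
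\end{equation}
natural in $M$ and compatible with $\natural$. For $g=1$ and $W\in Z(\Bc)$, a morphism $\varphi\colon M\to W\otimes W^*$ corresponds to the following net. The two $W$-legs of the coupon $\varphi$ are joined along the longitude. A meridian labeled by $\sum_{K\in\Irr\Bc}d_KK$ crosses them once, by the half-braiding of $W$.

\section{The algebra of coinvariants}\label{sec:algebra}

Let $A_g$ be the largest quotient of $\LL^{\otimes g}$ on which $\Gamma_g$ acts trivially. By (M1), $A=\bigoplus_{g\ge0}A_g$ is a graded algebra generated in degree one. By (M2) it is commutative and has trivial twist. We put
\[
\bar A=A/(u-1)=\operatorname{colim}\bigl(A_0\xrightarrow{\,u\,}A_1\xrightarrow{\,u\,}\cdots\bigr).
\]

\subsection{The handle relations}
Let $Q$ be a quotient algebra of $A$, not necessarily graded, and let $z\colon\LL\to Q$ be the canonical map. The morphism $z\iota_X\colon X\otimes X^*\to Q$ corresponds to a morphism $X\to Q\otimes X$, and hence to an endomorphism $\zeta_X$ of $F(X)$. Note that $\zeta_\one$ is multiplication by $u$.

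The image in $\Hom(W,Q)$ of a diagram in $D_g$ can now be computed as follows. Apply $F$, insert $\zeta$ along each standard cut with the strands oriented clockwise around the hole, forget the holes, and evaluate in the plane. Any two cut systems differ by a diffeomorphism of $D_g$ that fixes the base. By (M2), \emph{every cut system gives the same result.}

\begin{lemma}\label{lem:relations}
\begin{enumerate}[label=(\alph*)]
\item We have $a\circ\zeta_X=\zeta_Y\circ a$ for every module map $a\colon F(X)\to F(Y)$.
\item We have $\zeta_{X\otimes Y}\circ(\zeta_X\otimes\id)=\zeta_{X\otimes Y}\circ(\id\otimes\zeta_Y)$. In particular, $\zeta_X^2=u\,\zeta_X$.
\item If $X$ is simple and $\theta_X\ne1$, then $\zeta_X=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By linearity and the semisimplicity of $\Cc$, we may assume that $a$ lifts to a morphism $\varphi\colon X\to\LL^{\otimes h}\otimes Y$. In $D_{h+1}$, draw a strand that leaves the base with label $X$, runs clockwise around one hole, and returns with label $Y$. At its top place the coupon $\varphi$, whose other legs encircle the remaining $h$ holes on the outer side of the strand. The cut from the first hole may run to the left, across $X$, or to the right, across $Y$. The two evaluations are the mates of $a\circ\zeta_X$ and $\zeta_Y\circ a$.

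(b) View the handlebody of genus two as a lower ball, containing the base, joined to an upper ball by three tubes. Let $X$ and $Y$ run up through the left and middle tubes, and return together through the right one. With cuts across the two outer tubes, the diagram evaluates to the mate of $\zeta_{X\otimes Y}\circ(\zeta_X\otimes\id)$. Now exchange the left and middle tubes by passing one in front of the other. The diagram acquires a crossing $c$ of $X$ and $Y$ in the lower ball and its inverse in the upper ball. It then evaluates to the mate of $\zeta_{X\otimes Y}\circ c^{-1}(\zeta_Y\otimes\id)c$. If $c$ is the crossing that makes $F(X)$ central, this is $\zeta_{X\otimes Y}\circ(\id\otimes\zeta_Y)$. The second identity is the case $Y=\one$.

(c) This is the invariance of $z$ under $\bigoplus_X\theta_X\otimes\id$.
\end{proof}

\subsection{Finiteness}
Put $G_0=\bigoplus_{X\in\Irr\Cc}X$ and let $H=G_0\otimes G_0^*$ be the comatrix coalgebra. For an algebra $Q$, let $\Lambda(Q)=\Hom(H,Q)$ be the convolution algebra. It is the opposite of $\End_Q(Q\otimes G_0)$. Since $Q\otimes G_0$ is a compact projective generator, $Q$-modules are equivalent to $\Lambda(Q)$-modules, and those that lie in $\Cc$ correspond to the finite-dimensional ones.

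\begin{lemma}\label{lem:null}
Let $Q$ be a graded commutative algebra with $Q_0=\one$, generated by $Q_1\in\Cc$. Suppose that $Q_1$ maps to zero in every simple quotient algebra of $Q$ that lies in $\Cc$. Then $Q_g=0$ for large $g$.
\end{lemma}

\begin{proof}
The graded algebra $\Lambda=\Lambda(Q)$ is generated in degrees $0$ and $1$, because $G_0$ contains every simple object. We claim that it satisfies a polynomial identity. Let $m_n$ and $\Delta_n$ be the iterated product of $Q$ and coproduct of $H$. As $m_n$ is invariant under braids, for each $\pi\in S_n$ there is a braid $b_\pi$ such that
\[
a_{\pi(1)}\cdots a_{\pi(n)}=m_n\circ(a_1\otimes\dots\otimes a_n)\circ b_\pi\circ\Delta_n
\qquad\text{for all }a_1,\dots,a_n\in\Lambda .
\]
The dimension of $\Hom(H,H^{\otimes n})$ grows at most exponentially. For large $n$ the $n!$ morphisms $b_\pi\circ\Delta_n$ are therefore linearly dependent, which proves the claim.

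A finitely generated $\CC$-algebra with a polynomial identity has only finite-dimensional simple modules \cite[13.10.3]{MR}, and its Jacobson radical is nilpotent \cite{Bra}. So any simple $Q$-module $M$ lies in $\Cc$. The image of $Q$ in $M\otimes M^*$ has no nonzero nilpotent ideal, since such an ideal would annihilate $M$. By Theorem~\ref{thm:CST} this image is a product of simple algebras. Hence $Q_1$ acts as zero on $M$. The positive-degree part of $\Lambda$ thus lies in the Jacobson radical and is nilpotent.
\end{proof}

\begin{proposition}\label{prop:finite}
There is an integer $\delta_0\ge0$ such that $u\colon A_{g-1}\to A_g$ is an isomorphism for $g>\delta_0$. In particular, $\bar A\cong A_g$ for $g\ge\delta_0$, and $\bar A$ lies in $\Cc$.
\end{proposition}

\begin{proof}
Let $B\in\Cc$ be a simple quotient of $A/uA$. By Lemma~\ref{lem:relations}, $\zeta_{G_0}$ is a central element of square zero in the semisimple algebra $\Lambda(B)$. It is therefore zero, so $\LL\to B$ is zero. By Lemma~\ref{lem:null}, $u\colon A_{g-1}\to A_g$ is surjective for large $g$. These objects have finite length, so $u$ is eventually bijective.
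\end{proof}

\subsection{The simple factors}

\begin{proposition}\label{prop:etale}
The algebra $\bar A$ is a finite, possibly empty, product $\prod_{\chi\in\Xc}B_\chi$ of simple algebras.
\end{proposition}

\begin{proof}
Let $I$ be the largest nilpotent ideal of $\bar A$. By Theorem~\ref{thm:CST}, $\bar A/I$ is separable. Its Hochschild $2$-cocycles are therefore coboundaries. As in the Wedderburn--Malcev theorem, the projection $q\colon\bar A\to\bar A/I$ then has a section $s$ that is an algebra map. By Lemma~\ref{lem:relations}, $\zeta=\zeta_{G_0}$ is a central idempotent of $\Lambda(\bar A)$. The element $sq\zeta$ is an idempotent congruent to $\zeta$ modulo the nilpotent ideal $\Hom(H,I)$. Commuting idempotents with nilpotent difference are equal, so $\zeta=sq\zeta$. The image of $\zeta\colon H\to\bar A$ generates $\bar A$. Hence $s$ is surjective and $I=0$.
\end{proof}

The map $\LL^{\otimes g}\to B_\chi$ induces an invariant functional
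\[
z_{\chi,g}\colon\VV_g\longrightarrow\Hom(\one,B_\chi)=\CC .
\]
The coinvariants of $\VV_g$ are $\Hom(\one,A_g)$. Thus \emph{the $z_{\chi,g}$ form a basis of $(\VV_g^*)^{\Map_g}$ for $g\ge\delta_0$.}

\begin{proposition}\label{prop:E}
Let $B=B_\chi$, and let $\Dc\subset\Bc=\Cc_B$ be the local modules. There is a fusion subcategory $\Ec\subset\Dc$ such that $\zeta_X$ is the projector onto the largest summand of $F(X)$ that lies in $\Ec$. It has trivial twist, it equals its centralizer $\Ec'$ in $\Dc$, and $\dim B\cdot\dim\Ec=p_+$.
\end{proposition}

\begin{proof}
Every $B$-module in $\Cc$ is a summand of a free one. By Lemma~\ref{lem:relations}, $\zeta$ therefore acts on each simple module $M$ by a scalar $\zeta_M\in\{0,1\}$, which is $1$ for the unit. Let $\Ec$ consist of the sums of simple modules with $\zeta_M=1$. If $K,M,M'$ are simple and $K\subset M\otimes M'$, then Lemma~\ref{lem:relations}(b) gives $\zeta_K\zeta_M=\zeta_K\zeta_{M'}$. Hence $M^*\otimes K\in\Ec$ for all $M,K\in\Ec$, and $\Ec$ is a fusion subcategory.

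Let $M\in\Ec$ be simple, and let $X\in\Irr\Cc$ be a subobject of $M$. Then $M$ is a summand of $F(X)$, so $\zeta_X\ne0$ and $\theta_X=1$. Thus $\theta_M=\id$. Together with $\theta_B=\id$, the balancing identity shows that $M$ is local and that $\Ec\subset\Ec'$.

By (M3) and Frobenius reciprocity,
\[
p_+=\sum_{X\in\Irr\Cc}d_X\tr(\zeta_X)=\sum_{M\in\Irr\Ec}d_M\dim_\Cc M=\dim B\cdot\dim\Ec .
\]
Hence $(\dim\Ec)^2=\dim\Dc$. Since $\dim\Ec\cdot\dim\Ec'=\dim\Dc$ by \cite{Mug}, we get $\Ec=\Ec'$.
\end{proof}

\subsection{Homological stability}
Homology with coefficients in an object of $\Cc$ is defined one isotypic component at a time. By (M1), $M^q=\bigoplus_gH_q(\Gamma_g;\LL^{\otimes g})$ is a graded right $A$-module, and $M^0=A$.

\begin{proposition}\label{prop:stability}
The map $u\colon M^q_{g-1}\to M^q_g$ is an isomorphism for $g>\delta_0+(\delta_0+4)q$.
\end{proposition}

\begin{proof}
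For a graded right $A$-module $M$, let $\delta(M)\in[0,\infty]$ be the least $d$ such that $u\colon M_{g-1}\to M_g$ is invertible for all $g>d$. Define a complex $\Kc(M)$ by $\Kc_p(M)_g=M_{g-p}\otimes\LL^{\otimes p}$. Its differential is $\sum_{i=1}^p(-1)^{i-1}d_i$, where $d_i$ braids the $i$-th factor $\LL$ to the front and lets it act on $M$. Inserting $u$ as a new first factor is a null-homotopy for multiplication by $u$. Consequently,
\begin{equation}\label{eq:K1}
H_p\Kc(M)\text{ vanishes in degrees greater than }\delta(M)+p .
\end{equation}

Conversely, suppose that $H_0\Kc(M)$ and $H_1\Kc(M)$ vanish in degrees greater than $h$. Then $M$ is a quotient of a free module generated in degrees at most $h$. Since $\Kc$ is exact in $M$, the kernel is also generated in degrees at most $h$. So $M$ is the cokernel of a map between two such free modules, and
\begin{equation}\label{eq:K2}
\delta(M)\le\delta_0+h .
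\end{equation}

The cosets $\Gamma_g/\Gamma_{g-p}$ are the $(p-1)$-simplices of a semisimplicial set whose face maps are given by braiding handles. It is $\frac{g-3}{2}$-connected, by \cite[Section~5.6]{RWW} and \cite{HV}. Its augmented equivariant homology spectral sequence, with coefficients in $\LL^{\otimes g}$, has
\[
E^1_{p,q}=H_q(\Gamma_{g-p};\LL^{\otimes g})=\Kc_p(M^q)_g,\qquad E^2_{p,q}=H_p\Kc(M^q)_g,
\]
and $E^\infty_{p,q}=0$ for $g>2(p+q)$. For $p\le1$, the higher differentials leaving $E_{p,q}$ vanish. Those arriving there come from $E_{p+q-j+1,j}$ with $j<q$. By \eqref{eq:K1} and \eqref{eq:K2}, for $q\ge1$,
\[
\delta(M^q)\le\delta_0+\max\Bigl(2q+2,\ \max_{j<q}\bigl(\delta(M^j)+q-j+2\bigr)\Bigr).
\]
The claim follows by induction on $q$.
\end{proof}

\section{The stable cohomology}\label{sec:stable}

\subsection{The statement}
We can now state the main result.

\begin{theorem}\label{thm:main}
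Let $\Cc$ be an anomaly-free modular fusion category, and put $N=2\delta_0+8$. For $g\ge N(k+1)$, the product map
\[
(\VV_g^*)^{\Map_g}\otimes H^k(\Map_g;\CC)\longrightarrow H^k(\Map_g;\VV_g^*)
\]
is an isomorphism. The functionals $z_{\chi,g}$, $\chi\in\Xc$, form a basis of $(\VV_g^*)^{\Map_g}$.
\end{theorem}

The last assertion was proved above. By Proposition~\ref{prop:stability}, what remains is to compute the homology in the limit $g\to\infty$. We first prove a vanishing result for string-nets, and complete the argument in Section~\ref{sec:conclusion}.

\subsection{Local vanishing}\label{sec:local}
Here and in Section~\ref{sec:arcs}, $\Bc$ is any spherical fusion category, and $\Ec\subset\Bc$ is a fusion subcategory equipped with a symmetric braiding whose twist is trivial.

For a proper arc $a$, let $p_a$ be the projector onto the summands of \eqref{eq:cut} with $M\in\Ec$. It is unchanged by isotopies of $a$, during which the endpoints may slide along unmarked parts of the boundary. Projectors of disjoint arcs commute. If $a_1,\dots,a_r$, together with unmarked boundary segments, bound a disk, then
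\begin{equation}\label{eq:polygon}
p_{a_1}\cdots p_{a_{r-1}}=p_{a_1}\cdots p_{a_{r-1}}p_{a_r},
\end{equation}
because $\Ec$ is a fusion subcategory.

Fix an open interval $I\subset\partial\Sigma_g$, where $g\ge1$. Consider systems of disjoint arcs with endpoints in $I$, pairwise non-parallel and not parallel to the boundary, that cut $\Sigma_g$ into disks. Up to isotopy, with endpoints sliding in $I$, they form a poset $\Tc$. It is contractible \cite{Har86,Pen}. By \eqref{eq:polygon} and the connectedness of $\Tc$, the projector $p=\prod_{a\in\alpha}p_a$ is independent of $\alpha\in\Tc$. We obtain a $\Gamma_g$-equivariant decomposition
\[
\SN(\Sigma_g)=\SN_\Ec(\Sigma_g)\oplus J_g,\qquad J_g=\ker p,
\]
where $\SN_\Ec$ denotes nets with labels in $\Ec$. Such a net can be evaluated by immersing its ribbon graph in the plane and using the symmetry at the crossings. Composing this evaluation with $p$ gives an invariant functional
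\[
\varepsilon\colon\SN(\Sigma_g)\longrightarrow\CC .
\]

Let $\varepsilon_1\colon U\LL_Z\to\one$ be the morphism that induces $\varepsilon$ for $g=1$ under \eqref{eq:SNRT}. Then $\varepsilon$ is induced by $\varepsilon_1^{\otimes g}$ in every genus. Indeed, a net is a sum of nets in which the $i$-th handle is joined to the rest by a single simple strand $M_i$. After $p$ is applied, that handle evaluates to a morphism $M_i\to\one$, which vanishes unless $M_i=\one$.

The coinvariants $R=\bigoplus_g\SN(\Sigma_g)_{\Gamma_g}$ form a commutative ring under $\natural$, which acts on $\bigoplus_gH_k(\Gamma_g;\SN(\Sigma_g))$. The map $\varepsilon\colon R\to\CC$ is a ring homomorphism. The empty net $t\in\SN(\Sigma_1)$ has $\varepsilon(t)=1$.

\begin{lemma}\label{lem:local}
There are $h\ge1$ and $f\in\SN(\Sigma_h)$ with $\varepsilon(f)\ne0$ and the following property. Let $O$ be an annulus, and let $\nu_M$ be a single strand joining its two boundary circles, with simple label $M\notin\Ec$. Then $\nu_M\,\natural\,f$ vanishes in the coinvariants of $\SN(O\,\natural\,\Sigma_h;M,M^*)$ under the mapping class group.
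\end{lemma}

\begin{proof}
Let $A'$ be the algebra of Section~\ref{sec:algebra} for the category $Z(\Bc)$. The maps $\varepsilon_1^{\otimes g}$ define an algebra map $UA'\to\one$, whose value on $u$ is $\dim\Ec\ne0$. After rescaling, it makes $\one$ a module over $U\bar A'$. This algebra is separable by Proposition~\ref{prop:etale}, so the module map $U\bar A'\to\one$ has a section $e$. The kernel of $U\bar A'\to\one$ annihilates $e$. By Proposition~\ref{prop:finite}, we can lift $e$ to a net $f_0\in\SN(\Sigma_{h-1})$ with $h$ so large that $A'_h\cong\bar A'$. Then $\varepsilon(f_0)\ne0$.

Fix a non-separating arc $a$ in $\Sigma_1$. Since $\varepsilon_1\circ(1-p_a)=0$, we have
\begin{equation}\label{eq:f0}
\bigl((1-p_a)y\bigr)\,\natural\,f_0=0\quad\text{in the coinvariants}
\end{equation}
for every net $y$ on $\Sigma_1$, with any boundary label. By \eqref{eq:cut}, the same holds for every net $y$ on $O\,\natural\,\Sigma_1$. It also holds for any other non-separating arc in $O\,\natural\,\Sigma_1$ whose endpoints lie in the same unmarked boundary interval as those of $a$, since a mapping class takes such an arc to $a$.

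Let $b$ be an arc with endpoints in this interval that runs once around $O$ and meets $\nu_M$ once. Let $a'$ be the concatenation of $a$ and $b$, so that $a,a',b$ bound a triangle. The arc $a'$ is non-separating. We have $p_b(\nu_M\,\natural\,t)=0$, and hence $p_ap_{a'}(\nu_M\,\natural\,t)=0$ by \eqref{eq:polygon}. Therefore
\[
\nu_M\,\natural\,t=(1-p_a)(\nu_M\,\natural\,t)+(1-p_{a'})\,p_a(\nu_M\,\natural\,t).
\]
By \eqref{eq:f0}, the net $f=t\,\natural\,f_0$ has the required property.
\end{proof}

\subsection{Resolution by arcs}\label{sec:arcs}
Let $P$ be a surface and $S\subset\partial P$ a subset. Consider the simplicial complex whose vertices are the isotopy classes, \emph{with fixed endpoints}, of proper arcs ending in $S$. Its simplices are the finite systems of arcs that can be made disjoint, endpoints included. Define a chain complex $K(P,S)$ by
\[
K_j(P,S)=\bigoplus_{\dim\sigma=j}J_\sigma,\qquad J_\sigma=\prod_{a\in\sigma}(1-p_a)\,\SN(P),
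\]
with the simplicial differential. The mapping class group $\Map(P)$ acts on it, and it has an equivariant augmentation to $\SN(P)$.

\begin{lemma}\label{lem:lift}
Every class in $H_k(\Gamma_g;J_g)$ lifts to the hyperhomology group $H_k(\Gamma_g;K(\Sigma_g,S))$ for some finite set $S\subset I$.
\end{lemma}

\begin{proof}
Homology commutes with filtered colimits, so it suffices to treat $S=I$. For $\alpha\in\Tc$, let $\widetilde{\Tc}_\alpha$ be the poset of simplices that consist of one or more parallel copies of each arc of $\alpha$. Let $\widetilde{\Tc}$ be the union of these posets.

We claim that $\widetilde{\Tc}_\alpha$ is contractible. Choose the copies one arc of $\alpha$ at a time. Given the earlier choices, the two endpoints $x<y$ of a copy of the next arc must lie in prescribed open subintervals of $I$. Several copies are disjoint precisely when their pairs $(x,y)$ are strictly nested. Nesting makes the admissible pairs a nonempty directed poset, so the possible choices form a contractible complex. Removing some earlier copies only enlarges this complex. Each stage is thus a Grothendieck construction over the previous one with contractible fibers, and the claim follows from Thomason's theorem \cite{Tho}. In the same way, $\widetilde{\Tc}$ is a Grothendieck construction over $\Tc$ with fibers $\widetilde{\Tc}_\alpha$. It is therefore contractible.

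Form the $\Gamma_g$-equivariant double complex
\[
Y_{i,j}=\bigoplus_{\tau_0<\dots<\tau_i\text{ in }\widetilde{\Tc}}\ \ \bigoplus_{\sigma\subset\tau_0,\ \dim\sigma=j}J_\sigma .
\]
For fixed $\tau_0$, the inner complex is a resolution of $J_g$. Indeed, on a joint eigenspace of the commuting projectors $p_a$, $a\in\tau_0$, it is the chain complex of the simplex spanned by the arcs with $p_a=0$. Since $\widetilde{\Tc}$ is contractible, the augmentation $\operatorname{Tot}Y\to J_g$ is a quasi-isomorphism. It factors through $K(\Sigma_g,I)$.
\end{proof}

\begin{lemma}\label{lem:kill}
For every $x\in H_k(\Gamma_g;J_g)$ there is an integer $m$ with $x\cdot f^{k+1}t^m=0$.
\end{lemma}

\begin{proof}
Lift $x$ as in Lemma~\ref{lem:lift}. Given a connected surface $P$ with $S\subset\partial P$, construct $P^+$ as follows. Take a new disk $D$ and join it to $P$ by $2|S|$ bands, whose feet lie immediately to the left and to the right of each point of $S$. Then attach $\Sigma_h$ to $D$. The points of $S$ remain on the boundary. Placing $f$ on $\Sigma_h$ defines a chain map $K(P,S)\to K(P^+,S)$, equivariant for $\Map(P)\to\Map(P^+)$. We claim that
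\begin{equation}\label{eq:ghost}
H_q(\Map(P);K_j(P,S))\longrightarrow H_q(\Map(P^+);K_j(P^+,S))\quad\text{is zero for all }j,q .
\end{equation}

The stabilizer of a simplex $\sigma$ fixes each of its arcs, as their endpoints are distinct. By Shapiro's lemma, it suffices to show that $H_q(\Stab\sigma;J_\sigma)\to H_q(\Stab^+\sigma;J^+_\sigma)$ is zero, where $+$ refers to $P^+$. Choose $a\in\sigma$. Let $T\subset P$ be a strip along one side of $a$, disjoint from the other arcs, whose two short sides contain the feet of the adjacent bands. The strip, these two bands and $D$ form an annulus $O\subset P^+$.

Every element of $\Stab\sigma$ has a representative that is the identity on $T$. The group $\Map(O\,\natural\,\Sigma_h)$ fixes $\sigma$, and so we obtain a homomorphism
\[
\Stab\sigma\times\Map(O\,\natural\,\Sigma_h)\longrightarrow\Stab^+\sigma .
\]
By \eqref{eq:cut}, $J_\sigma=\bigoplus_{M\notin\Ec}J_{\sigma,M}$, where the nets in $J_{\sigma,M}$ meet $T$ in a single transverse strand with simple label $M$. We may regard them as nets on the complement of $T$. Gluing then defines a map
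\[
J_{\sigma,M}\otimes\SN(O\,\natural\,\Sigma_h;M,M^*)\longrightarrow J^+_\sigma,
\]
equivariant for the homomorphism above. Our chain map is obtained from it by inserting $\nu_M\,\natural\,f$ in the second factor. The induced map on homology depends only on the class of $\nu_M\,\natural\,f$ in the coinvariants. That class is zero by Lemma~\ref{lem:local}, which proves \eqref{eq:ghost}.

The group $H_k(\Map(P);K(P,S))$ has a filtration $0=F_{-1}\subset\dots\subset F_k$, whose quotients are subquotients of the groups in \eqref{eq:ghost}. Passing from $P$ to $P^+$ therefore sends $F_j$ into $F_{j-1}$. Starting from $P=\Sigma_g$ and repeating the construction $k+1$ times, we kill the lift of $x$. Hence we also kill $x$.

Finally, embed the resulting surface in some $\Sigma_{g'}$, extending nets by the empty net. After slight shrinking, $\Sigma_g$ and the $k+1$ copies of $\Sigma_h$ are disjoint subsurfaces, each with one boundary circle. By the classification of surfaces, they are in standard position up to a diffeomorphism. The image of $x$ is therefore $x\cdot f^{k+1}t^m$, where $m=g'-g-(k+1)h$.
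\end{proof}

\begin{proposition}\label{prop:nets}
Let $x\in H_k(\Gamma_g;\SN(\Sigma_g))$ satisfy $\varepsilon_*x=0$ in $H_k(\Gamma_g;\CC)$. Then $x\cdot r=0$ for some homogeneous $r\in R$ with $\varepsilon(r)\ne0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:kill} and the commutativity of $R$, we may assume that $x$ has coefficients in $\SN_\Ec(\Sigma_g)$. By Deligne's theorem \cite{Del}, $\Ec$ is the category of representations of a finite group $G$ on super vector spaces, with parity given by a central element. Evaluating nets on flat $G$-bundles gives an isomorphism
\[
\SN_\Ec(\Sigma_g)\cong\CC[\Hom(\pi_1\Sigma_g,G)]^G,
\]
by \eqref{eq:cut} and the Peter--Weyl theorem. It respects $\Gamma_g$ and $\natural$, and it turns $\varepsilon$ into the coefficient of the trivial homomorphism.

Now $\CC[\Hom(\pi_1\Sigma_g,G)]$ is the string-net space of $\vect_G$. For the subcategory $\vect\subset\vect_G$, the space $J_g$ is spanned by the nontrivial homomorphisms. Since $\varepsilon_*x=0$, the class $x$ has coefficients in this summand. By Lemma~\ref{lem:kill} for $\vect\subset\vect_G$, it is annihilated by a homogeneous element $r_0$ in which the trivial homomorphism has nonzero coefficient. The product $r$ of the $G$-conjugates of $r_0$ is $G$-invariant, so it comes from $\SN_\Ec$. Taking $G$-invariants commutes with homology, and hence $x\cdot r=0$.
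\end{proof}

\subsection{Comparison with string-nets}
We return to $\Cc$. Let $B\in\Cc$ be a simple commutative algebra with trivial twist, and let $\Ec=\Ec'\subset\Dc$ be a fusion subcategory with trivial twist. Let $z\colon F\LL\to\one$ be the morphism in $\Bc=\Cc_B$ whose components are the mates of the projectors $\zeta_X$ of $F(X)$ onto its $\Ec$-part. For the pairs $(B,\Ec)$ of Proposition~\ref{prop:E}, $z$ is the module map that extends $\LL\to B_\chi$.

By \eqref{eq:center}, $U\LL_Z=F\LL\otimes\LL_{\overline\Dc}$. Let $z'\colon\LL_{\overline\Dc}\to\one$ be $\dim\Ec$ times the evaluation on the summands $Y\otimes Y^*$ with $Y\in\Ec$, and zero on the others.

\begin{lemma}\label{lem:formula}
We have $\varepsilon_1=z\otimes z'$.
\end{lemma}

\begin{proof}
Let $W=X\boxtimes Y$ be simple, and consider the net on $\Sigma_1$ given by an element $\varphi$ of $\Hom_\Bc(\one,W\otimes W^*)=\End_\Bc(UW)$, as in Section~\ref{sec:nets}. The projector $p$ restricts the labels of the meridian to $\Ec$, and inserts the projector $\pi$ of $UW$ onto its $\Ec$-part. Immersing the net in the plane creates one more crossing of the meridian with the longitude. That crossing is evaluated by the symmetry of $\Ec$, which is the half-braiding of $\Ec\subset\overline\Dc\subset Z(\Bc)$.

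The strand $W$ is thus encircled, in $Z(\Bc)$, by a loop labeled $\sum_{K\in\Irr\Ec}d_KK$. This loop acts as $\dim\Ec$ if $W$ centralizes $\Ec$, and as zero otherwise \cite{Mug}. Now $W$ centralizes $\Ec$ exactly when $Y\in\Ec'=\Ec$, and in that case $\pi=\zeta_X\otimes\id_Y$. The value of the net is then $\dim\Ec\cdot\tr((\zeta_X\otimes\id_Y)\circ\varphi)$, as claimed.
\end{proof}

Now take $B=B_\chi$ and $\Ec$ as in Proposition~\ref{prop:E}. Put $\WW_g=\Hom_\Bc(\one,F\LL^{\otimes g})$, and write $z\colon\WW_g\to\CC$ for the invariant functional induced by $z^{\otimes g}$.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}[label=(\alph*)]
\item The space $\WW_g$ contains a $\Gamma_g$-invariant vector $w$ with $z(w)=1$.
\item If $x\in H_k(\Gamma_g;\WW_g)$ and $z_*x=0$, then $x\cdot r=0$ for some $h$ and some $r\in\WW_h$ with $z(r)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\SN(\Sigma_g)=\Hom_\Bc(\one,F\LL^{\otimes g}\otimes\LL_{\overline\Dc}^{\otimes g})$, with the diagonal action of $\Gamma_g$. By Lemma~\ref{lem:formula}, $\varepsilon$ is induced by $z^{\otimes g}\otimes z'^{\otimes g}$. Both $\varepsilon$ and $z^{\otimes g}\ne0$ are invariant, so $z'^{\otimes g}$ is invariant as well. The maps
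\[
\rho=\id\otimes z'^{\otimes g}\colon\SN(\Sigma_g)\longrightarrow\WW_g
\]
are therefore equivariant. They are multiplicative, because $z'$ is a morphism in $\overline\Dc$, and they satisfy $z\rho=\varepsilon$. For (a), apply $\rho$ to the empty net.

Applying $z^{\otimes g}\otimes\id$ to the empty net gives an invariant morphism $v\colon\one\to\LL_{\overline\Dc}^{\otimes g}$ with $z'^{\otimes g}v=1$. Hence $y\mapsto y\otimes v$ is an equivariant section of $\rho$. For (b), apply Proposition~\ref{prop:nets} to $x\otimes v$, and then apply $\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:conclusion}
Fix $k$, and put
\[
\bar M=\operatorname{colim}_gH_k(\Gamma_g;\LL^{\otimes g}),\qquad E=\operatorname{colim}_gH_k(\Gamma_g;\CC).
\]
Then $\bar M$ is an $\bar A$-module, so $\bar M=\bigoplus_{\chi\in\Xc}\bar M_\chi$, where $\bar M_\chi$ is a $B_\chi$-module. Fix $\chi$ and write $B=B_\chi$. The maps $\LL^{\otimes g}\to B$ induce a $B$-module map $\phi\colon\bar M_\chi\to E\otimes B$. We claim that
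\begin{equation}\label{eq:stableiso}
\phi\colon\Hom(\one,\bar M_\chi)\longrightarrow E\quad\text{is an isomorphism.}
\end{equation}

Since $B$ is a simple $B$-module, the cokernel of $\phi$ is $E''\otimes B$ for a quotient $E''$ of $E$. The composite $H_k(\Gamma_g;\WW_g)\xrightarrow{z_*}H_k(\Gamma_g;\CC)\to E''$ is then zero for every $g$. Its first arrow is surjective by Lemma~\ref{lem:transfer}(a). So $E''=0$, and \eqref{eq:stableiso} is surjective because $\Cc$ is semisimple.

Next, let $x\colon\one\to\bar M_\chi$ satisfy $\phi x=0$. For large $g$ it is represented by a class with coefficients in $\VV_g\subset\WW_g$ that is killed by $z_*$. Choose $r$ as in Lemma~\ref{lem:transfer}(b). Its image $\bar r\in\Hom_\Bc(\one,FB)$ is nonzero, because $z(r)\ne0$. Let $\hat x\colon B\to\bar M_\chi$ be the module map generated by $x$. The equation $x\cdot r=0$ gives $F(\hat x)\circ\bar r=0$. As $F$ is exact, $\hat x$ is not injective. As $B$ is simple, $\hat x=0$. This proves \eqref{eq:stableiso}.

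Apply Proposition~\ref{prop:stability} to $\Cc$ and to $\vect$. It shows that $(z_{\chi,g})_\chi\colon\VV_g\to\CC^\Xc$ induces an isomorphism on $H_j(\Gamma_g;-)$ for $g\ge\delta_0+(\delta_0+4)j$. Suppose that $g\ge N(k+1)$. This map is then surjective, and its kernel $\VV'$ satisfies $H_j(\Gamma_g;\VV')=0$ for $j\le k$.

It remains to close up the surface. Let $\Map_g^1$ be the mapping class group of the closed surface with one marked point. The Gysin sequence of the central extension $\mathbb Z\to\Gamma_g\to\Map_g^1$ shows, by induction on $j$, that $H_j(\Map_g^1;\VV')=0$ for $j\le k$. The kernel of $\Map_g^1\to\Map_g$ is a surface group of nonzero Euler characteristic. By transfer, $H_j(\Map_g;\VV')$ is a summand of $H_j(\Map_g^1;\VV')$, and so it vanishes too. Hence $H_k(\Map_g;\VV_g)\cong H_k(\Map_g;\CC)^\Xc$. The theorem is the dual statement. \qed

\section{Consequences and further questions}\label{sec:final}

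\subsection{Modular invariants and Lagrangian algebras}
Let $L$ be a Lagrangian algebra in $\Cc$. Define $z_L\colon\LL\to L$ by letting $\zeta_X$ be the projector of $L\otimes X$ onto its unit-isotypic part in $\Cc_L$. Up to normalization, this is the handle obtained by sewing the product and coproduct of the Frobenius algebra $L$. Multiplying $g$ copies gives a morphism $\LL^{\otimes g}\to L$, and hence the \emph{partition function} $z_{L,g}\colon\VV_g\to\CC$.

\begin{theorem}\label{thm:lagrangian}
Let $\Cc$ be anomaly-free and pseudo-unitary. For $g\ge N$, the partition functions $z_{L,g}$, where $L$ runs over the isomorphism classes of Lagrangian algebras in $\Cc$, form a basis of $(\VV_g^*)^{\Map_g}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:formula} with $B=L$ and $\Ec=\Dc=\vect$, the morphisms $\LL^{\otimes g}\to L$ are $\Gamma_g$-invariant. They define an algebra map $\bar A\to L$. Since $\Hom(\one,L)=\CC$, it factors through exactly one $B_\chi$, and then $z_{L,g}=z_{\chi,g}$. We must show that $L\mapsto\chi$ is a bijection.

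Fix $\chi$, with $B$ and $\Ec$ as in Proposition~\ref{prop:E}. The symmetric category $\Ec$ has trivial twist and positive dimensions, so it is $\Rep(G)$ for a finite group $G$. Let $L_\chi$ be the algebra $\Fun(G)\in\Ec$, regarded as an algebra in $\Cc$. It is commutative and separable, with trivial twist and $\Hom(\one,L_\chi)=\CC$. Its dimension is $\dim B\cdot|G|=p_+$, so it is Lagrangian. For a simple $B$-module $M$ and any commutative algebra $L$ over $B$, we have
\begin{equation}\label{eq:adj}
\Hom_L(L\otimes_BM,L)=\Hom_B(M,L).
\end{equation}
Thus $L_\chi\otimes_BM$ contains the unit only if $M\in\Ec$, and in that case it is a multiple of the unit. Induction to $\Cc_{L_\chi}$ therefore takes the projector onto $\Ec$ to the projector onto the unit-isotypic part. This means that $L_\chi\mapsto\chi$.

Conversely, suppose that $L\mapsto\chi$. Then induction to $\Cc_L$ has the same effect on the projectors. By \eqref{eq:adj}, $L$ lies in $\Ec$. As a simple commutative algebra in $\Rep(G)$, it is $\Fun(G/K)$ for a subgroup $K$. Its dimension there is $p_+/\dim B=|G|$. So $K$ is trivial and $L\cong L_\chi$.
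\end{proof}

In the pseudo-unitary case, triviality of the twist can be omitted from the definition of a Lagrangian algebra. Indeed, $\Cc\simeq Z(\Cc_L)$ in any case \cite{DMNO}, and the spherical structure with positive dimensions is unique.

\subsection{Irreducibility and rigidity}\label{sec:rigid}
From now on $\Cc$ is an arbitrary modular fusion category, so $\VV_g$ is a projective representation. The category $\Cc\boxtimes\overline{\Cc}\simeq Z(\Cc)$ is anomaly-free, and its representation is the self-dual representation $\End\VV_g$.

\begin{theorem}\label{thm:rigid}
For $g$ sufficiently large, $H^1(\Map_g;\End\VV_g)=0$. If $\Cc$ is pseudo-unitary, the dimension of the commutant of $\Map_g$ in $\End\VV_g$ is the number of equivalence classes of indecomposable semisimple module categories over $\Cc$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main} for $Z(\Cc)$, as $H^1(\Map_g;\CC)=0$. The second follows from Theorem~\ref{thm:lagrangian}, since Lagrangian algebras in $Z(\Cc)$ are in bijection with these module categories \cite[Proposition~4.8]{DMNO}.
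\end{proof}

The representations $\VV_g$ are semisimple \cite{God3}. We therefore obtain an irreducibility criterion.

\begin{corollary}
Let $\Cc$ be pseudo-unitary and $g$ sufficiently large. Then $\VV_g$ is irreducible if and only if $\Cc$ itself is the only indecomposable semisimple module category over $\Cc$. \qed
\end{corollary}

For $SU(2)$ at level $\ell$, the module categories correspond to the ADE diagrams with Coxeter number $\ell+2$ \cite{Ost}. A semisimple algebra of dimension at most three is commutative. So in large genus $\VV_g$ is multiplicity-free. It is irreducible if $\ell$ is odd or $\ell=2$, has three summands if $\ell\in\{10,16,28\}$, and has two for all other even $\ell\ge4$.

\subsection{Conformal blocks of vertex operator algebras}
Let $V$ be a strongly rational vertex operator algebra. By \cite{DW}, its coinvariants make the category $\Cc_V$ of $V$-modules a modular fusion category, and their monodromy is the representation $\VV_g$ of $\Cc_V$. The endomorphisms of the bundle of coinvariants form a local system $\End\VV_g$ on the moduli stack $\mathcal M_g$. The bulk algebras of the FRS construction are the Lagrangian algebras in $\Cc_V\boxtimes\overline{\Cc}_V$. They correspond to the Morita classes of simple special symmetric Frobenius algebras in $\Cc_V$ \cite{KR}. Theorems~\ref{thm:main} and~\ref{thm:lagrangian} now give the following.

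\begin{corollary}
There is an integer $N_V$ such that, for $g\ge N_V(k+1)$,
\[
H^k(\mathcal M_g;\End\VV_g)\cong H^0(\mathcal M_g;\End\VV_g)\otimes H^k(\mathcal M_g;\CC).
\]
In particular, the projective local system of conformal blocks is rigid in large genus. If $\Cc_V$ is pseudo-unitary and $g\ge N_V$, the FRS partition functions, one for each Morita class, form a basis of the flat sections of $\End\VV_g$. \qed
\end{corollary}

\subsection{Effective bounds and the non-semisimple case}\label{sec:questions}
The only ineffective step in the proof is Proposition~\ref{prop:finite}. Any bound on $\delta_0$ would make all the results above explicit.

\begin{question}
Can $\delta_0$ be bounded by an explicit function of the Frobenius--Perron dimension of $\Cc$?
\end{question}

McRae \cite{McR} has shown that every simple, self-dual, $\mathbb N$-graded, $C_2$-cofinite vertex operator algebra has a modular tensor category of modules, which need not be semisimple. The algebra $A$ can be defined for such a category. However, Dehn twists then have infinite order in general, and the decomposition \eqref{eq:cut} is no longer available.

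\begin{question}
Do the conformal blocks of a non-semisimple modular tensor category satisfy a form of homological stability, and what is their stable cohomology?
\end{question}

\begin{thebibliography}{99}

\bibitem{AF} J.~E. Andersen and J.~Fjelstad. Reducibility of quantum representations of mapping class groups. \emph{Lett. Math. Phys.} 91, 2010.

\bibitem{BK} B.~Bakalov and A.~Kirillov, Jr. \emph{Lectures on tensor categories and modular functors}. Amer. Math. Soc., 2001.

\bibitem{Bar} A.~Barbar. Automorphism-weighted ensembles from TQFT gravity. Preprint, 2025.

\bibitem{Bart} B.~Bartlett. Three-dimensional TQFTs via string-nets and two-dimensional surgery. arXiv:2206.13262.

\bibitem{Bra} A.~Braun. The nilpotency of the radical in a finitely generated PI ring. \emph{J. Algebra} 89, 1984.

\bibitem{CST} K.~Coulembier, M.~Stroi\'nski, and D.~Tubbenhauer. Simple algebras and exact module categories. arXiv:2501.06629.

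\bibitem{DW} C.~Damiolini and L.~Woike. Modular functors from conformal blocks of rational vertex operator algebras. arXiv:2507.05845.

\bibitem{DMNO} A.~Davydov, M.~M\"uger, D.~Nikshych, and V.~Ostrik. The Witt group of non-degenerate braided fusion categories. \emph{J. Reine Angew. Math.} 677, 2013.

\bibitem{Del} P.~Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.} 2, 2002.

\bibitem{DT} N.~Dunfield and W.~Thurston. Finite covers of random 3-manifolds. \emph{Invent. Math.} 166, 2006.

\bibitem{DS} A.~Dymarsky and A.~Shapere. TQFT gravity and ensemble holography. \emph{J. High Energy Phys.}, 2025.

\bibitem{EVW} J.~Ellenberg, A.~Venkatesh, and C.~Westerland. Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields. \emph{Ann. of Math.} 183, 2016.

\bibitem{EP} P.~Etingof and D.~Penneys. Rigidity of non-negligible objects of moderate growth in braided categories. arXiv:2412.17681.

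\bibitem{FFRS} J.~Fjelstad, J.~Fuchs, I.~Runkel, and C.~Schweigert. Uniqueness of open/closed rational CFT with given algebra of open states. \emph{Adv. Theor. Math. Phys.} 12, 2008.

\bibitem{FRS} J.~Fuchs, I.~Runkel, and C.~Schweigert. TFT construction of RCFT correlators. I. Partition functions. \emph{Nuclear Phys. B} 646, 2002.

\bibitem{God1} P.~Godfard. Rigidity of Fibonacci representations of mapping class groups. Preprint.

\bibitem{God2} P.~Godfard. Preprint on the rigidity of $SU(2)$ and $SO(3)$ quantum representations at prime levels, 2025.

\bibitem{God3} P.~Godfard. Semisimplicity of conformal blocks. arXiv:2507.06318.

\bibitem{Har85} J.~Harer. Stability of the homology of the mapping class groups of orientable surfaces. \emph{Ann. of Math.} 121, 1985.

\bibitem{Har86} J.~Harer. The virtual cohomological dimension of the mapping class group of an orientable surface. \emph{Invent. Math.} 84, 1986.

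\bibitem{HV} A.~Hatcher and K.~Vogtmann. Tethers and homology stability for surfaces. \emph{Algebr. Geom. Topol.} 17, 2017.

\bibitem{Kir} A.~Kirillov, Jr. String-net model of Turaev--Viro invariants. arXiv:1106.6033.

\bibitem{KO} A.~Kirillov, Jr. and V.~Ostrik. On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories. \emph{Adv. Math.} 171, 2002.

\bibitem{KR} L.~Kong and I.~Runkel. Cardy algebras and sewing constraints, I. \emph{Comm. Math. Phys.} 292, 2009.

\bibitem{Kor} J.~Korinman. Decomposition of some Witten--Reshetikhin--Turaev representations into irreducible factors. \emph{SIGMA} 15, 2019.

\bibitem{LL} A.~Landesman and I.~Levy. The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces. Preprint, 2024.

\bibitem{Liv} C.~Livingston. Stabilizing surface symmetries. \emph{Michigan Math. J.} 32, 1985.

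\bibitem{Lyu} V.~Lyubashenko. Invariants of $3$-manifolds and projective representations of mapping class groups via quantum groups at roots of unity. \emph{Comm. Math. Phys.} 172, 1995.

\bibitem{MW} I.~Madsen and M.~Weiss. The stable moduli space of Riemann surfaces: Mumford's conjecture. \emph{Ann. of Math.} 165, 2007.

\bibitem{MR} J.~C. McConnell and J.~C. Robson. \emph{Noncommutative Noetherian rings}. Amer. Math. Soc., 2001.

\bibitem{McR} R.~McRae. Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras. arXiv:2611.17732.

\bibitem{Mug} M.~M\"uger. On the structure of modular categories. \emph{Proc. London Math. Soc.} 87, 2003.

\bibitem{MSWY} L.~M\"uller, C.~Schweigert, L.~Woike, and Y.~Yang. The Lyubashenko modular functor for Drinfeld centers via non-semisimple string-nets. arXiv:2312.14010.

\bibitem{NRS} G.~Nebe, E.~Rains, and N.~Sloane. \emph{Self-dual codes and invariant theory}. Springer, 2006.

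\bibitem{Ost} V.~Ostrik. Module categories, weak Hopf algebras and modular invariants. \emph{Transform. Groups} 8, 2003.

\bibitem{Pen} R.~C. Penner. Decorated Teichm\"uller theory of bordered surfaces. \emph{Comm. Anal. Geom.} 12, 2004.

\bibitem{Put1} A.~Putman. Partial Torelli groups and homological stability. \emph{Algebr. Geom. Topol.} 23, 2023.

\bibitem{Put2} A.~Putman. The stable cohomology of the moduli space of curves with level structures. Preprint, 2022.

\bibitem{RWW} O.~Randal-Williams and N.~Wahl. Homological stability for automorphism groups. \emph{Adv. Math.} 318, 2017.

\bibitem{Rob} J.~Roberts. Irreducibility of some quantum representations of mapping class groups. \emph{J. Knot Theory Ramifications} 10, 2001.

\bibitem{RR} I.~Romaidis and I.~Runkel. Mapping class group representations and Morita classes of algebras. \emph{Quantum Topol.} 14, 2023.

\bibitem{Tho} R.~W. Thomason. Homotopy colimits in the category of small categories. \emph{Math. Proc. Cambridge Philos. Soc.} 85, 1979.

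\bibitem{Tur} V.~G. Turaev. \emph{Quantum invariants of knots and 3-manifolds}. De Gruyter, revised edition, 2010.

\end{thebibliography}
\end{document}
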